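\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\cc}{\mathbf c}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{Spanning trees on discretizations of Liouville\\ quantum spheres and the central charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

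\begin{document}
\maketitle

\noindent\textbf{Abstract.}
For $\gamma\in(0,2)$, we triangulate the unit-area $\gamma$-Liouville quantum sphere by a Poisson process of intensity $N$. We prove that the expected logarithm of the number of spanning trees is
$\mathsf aN-\frac{\log N}{3(1-\gamma^4/16)}+o(\log N)$.
We also prove that the covariance of this logarithm with a macroscopic observable converges to $-2$ times the derivative of the expectation of the observable in the matter central charge.

These are the predictions of Knizhnik--Polyakov--Zamolodchikov and David--Distler--Kawai, to first order in the exponent of the determinant, for the graph Laplacian itself and at every central charge below $1$.

\tableofcontents

\section{Introduction}

The subject of this article is the number $\tau$ of spanning trees on fine discretizations of a random surface. By Kirchhoff's theorem, $\tau$ is the product of the nonzero eigenvalues of the graph Laplacian, divided by the number of vertices.

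For a fixed flat surface the asymptotics of $\tau$ is understood. After Duplantier--David \cite{DD} and Kenyon \cite{Ken}, Finski \cite{Fin} related it to the analytic torsion of square-tiled surfaces, and Izyurov--Khristoforov \cite{IK} sharpened and extended his result. For regular subdivisions with $N$ vertices of a closed surface with cone angles $\theta_i$,
\begin{equation}\label{flat}
\log\tau=aN-\frac1{12}\sum_i\Big(\frac{2\pi}{\theta_i}-\frac{\theta_i}{2\pi}\Big)\log N+O(1).
\end{equation}

One of the main reasons for studying such expansions is Polyakov's theory of random surfaces \cite{Pol}, where $\tau^{-\delta/2}$ is the partition function of matter of central charge $\delta$. For $\gamma\in(0,2)$, put
\[
Q=\frac2\gamma+\frac\gamma2,\qquad \cc=25-6Q^2\in(-\infty,1),\qquad \gamma_{\rm str}(\cc)=1-\frac4{\gamma^2}.
\]
Suppose that a discretization of size $N$ of the $\gamma$-Liouville quantum sphere is weighted by $\tau^{-\delta/2}$. The works \cite{KPZ,Dav,DK} lead to two predictions. First, the total mass should be an exponential in $N$ times $N^{\gamma_{\rm str}(\cc+\delta)-\gamma_{\rm str}(\cc)}$. Second, the scaling limit should become the quantum sphere of central charge $\cc+\delta$. We prove both to first order in $\delta$.

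More precisely, let $\mu$ be the area measure of the unit-area quantum sphere \cite{DMS,DKRV}. It is a random probability measure on the Riemann sphere, defined up to M\"obius maps. Given $\mu$, let $\PP$ be a Poisson process of intensity $N\mu$. Join two points of $\PP$ if they lie on the boundary of an open round disk containing no point of $\PP$. The result is the \emph{Delaunay triangulation}, that is, the graph of the convex hull of $\PP$. It is unchanged by M\"obius maps. We denote its number of spanning trees by $\tau_N$, with $\tau_N=1$ if $\#\PP\le3$.

\begin{thm}\label{main1}
For every $\gamma\in(0,2)$ there is a constant $\mathsf a$ such that, as $N\to\infty$,
\begin{equation}\label{kpz}
\E\log\tau_N=\mathsf aN-\frac{\log N}{3(1-\gamma^4/16)}+o(\log N).
\end{equation}
\end{thm}

The coefficient of $-\log N$ is $3/5$ for pure gravity ($\gamma^2=8/3$) and $4/9$ for $\cc=-2$ ($\gamma^2=2$). As $\gamma\to0$, it tends to the heat coefficient $1/3$ of a smooth sphere.

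Let $M_{0,k}$ be the space of $k$-tuples of distinct points of the sphere modulo M\"obius maps. An \emph{observable of order $k$} is a function $F(\mu)=\int F_0\,d\mu^{\otimes k}$ with $F_0\in C_c^\infty(M_{0,k})$. The expectations of the observables of large odd order determine the law of the quantum sphere.

\begin{thm}\label{main2}
For every $\gamma\in(0,2)$ there is $k_0$ with the following property. For any observable $F$ of odd order $k\ge k_0$, the expectation $\E F$ is differentiable in $\cc$, and
\begin{equation}
\lim_{N\to\infty}\operatorname{Cov}\big(\log\tau_N,F\big)=-2\,\frac{d}{d\cc}\,\E F .
\end{equation}
\end{thm}

Since $\gamma_{\rm str}'(\cc)=\frac16(1-\gamma^4/16)^{-1}$, the two theorems can be restated as follows.

\begin{cor}
As $N\to\infty$,
\begin{align*}
\frac{d}{d\delta}\Big|_{\delta=0}\log\E\big[\tau_N^{-\delta/2}\big]&=-\frac{\mathsf a}2N+\gamma_{\rm str}'(\cc)\log N+o(\log N),\\
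\frac{d}{d\delta}\Big|_{\delta=0}\frac{\E\big[F\,\tau_N^{-\delta/2}\big]}{\E\big[\tau_N^{-\delta/2}\big]}&\longrightarrow\frac d{d\cc}\,\E F .
\end{align*}
\end{cor}

\begin{rem}
a) We differentiate before letting $N\to\infty$. Nothing is claimed for a fixed $\delta\ne0$, or for uniform planar maps.

b) The definition of $\tau_N$ involves only $\gamma$. So Theorem \ref{main2} recovers the relation $\cc=25-6Q^2$, up to the additive constant, from a count of spanning trees.

c) The same proof applies to $\tau_N\prod_v(\deg v)^\alpha$ for any real $\alpha$. Only $\mathsf a$ changes.
\end{rem}

Let us compare this with earlier work. The closest result is due to Ang--Park--Pfeffer--Sheffield \cite{APPS}. They replace the quantum surface by a regularized metric, to which Polyakov's formula applies, and show that weighting by a power of its zeta-regularized determinant shifts the central charge exactly. See \cite{Disk} for a related problem on the disk. The graph determinant is not given by Polyakov's formula: each microscopic scale contributes a lattice-dependent term of order $N$, and one has to show that such terms do not affect the answer. The Weyl law and the heat trace of the continuum Liouville Laplacian in a domain are studied in \cite{BW,BK}. Convergence of individual eigenvalues is known for certain planar maps \cite{OA}, but, as in \cite{Fin}, it does not control the determinant. To our knowledge, neither Theorem \ref{main1} nor Theorem \ref{main2} was known for any discretization of a quantum sphere.

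The proofs of \eqref{flat} use that the graph is exactly a lattice away from finitely many points. Here the surface is rough everywhere, and we use M\"obius symmetry instead. We write $\log\tau_N$ as a mass of random walk loops and sort the loops by capacity. Solving a Poisson equation turns the sum over scales into a martingale. At coarse scales its increments are determined by one number, which a Ward identity computes. In this way we never need a rate of convergence of random walk to Brownian motion.

In Section \ref{s2} we prove Theorems \ref{main1} and \ref{main2} modulo three statements. The Ward identity is proved in Section \ref{s3}, and the two statements about discrete loops in Section \ref{s4}. The Appendix contains computations with capacity.

\textbf{Notation.} $\D$ is the unit disk and $|z|_+=\max(|z|,1)$. We put $p=4/\gamma^2>1$, so that $2Q/\gamma=p+1$. The constants $C$ and $\eta>0$ may change from line to line. For a function $G$ of a measure $\nu$, we write $G'(\nu;y)$ and $G''(\nu;y,y')$ for its derivatives in the directions of Dirac masses.

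\section{Asymptotics of the discrete determinant}\label{s2}

Sections \ref{s21} and \ref{s22} reduce the problem to a neighborhood of one point. Section \ref{s23} constructs the martingale, and Sections \ref{s24} and \ref{s25} prove the main theorems.

\subsection{Quantum spheres and their embeddings}\label{s21}

Let $h$ be the Gaussian free field on $\C$ with covariance $\log(|z|_+|z'|_+/|z-z'|)$. Inside $\D$ its law is translation invariant. For a field $\phi$, put $\mu_\phi=\lim\eps^{\gamma^2/2}e^{\gamma\phi_\eps}d^2z$. M\"obius maps act by $g\cdot\phi=\phi\circ g^{-1}+Q\log|(g^{-1})'|$, and $\mu_{g\cdot\phi}=g_*\mu_\phi$.

We use the following standard facts \cite{BP}. The variable $Z=\mu_h(\D)$ has all moments of order in $(-\infty,p)$, and $\int_\D|z|^{-\gamma^2}d\mu_h$ has small positive moments. Weighting by $\mu_h(dy)$, $y\in\D$, shifts $h$ by $-\gamma\log|\cdot-y|$ in $\D$ (Girsanov's formula). In particular, almost surely no four Poisson points are cocircular.

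The \emph{Liouville field} $\LF$ is the law of $\phi=h+c-2Q\log|z|_+$, where $c$ is independent of $h$ with infinite law $e^{-2Qc}dc$. Write $\mu=\mu_\phi$, and $|\mu|$ for its total mass. We have $\LF=\int\LF_a\,da$, where $\LF_a$ lives on $\{|\mu|=a\}$ and is $a^{-p-2}$ times the image of $\LF_1$ under $\phi\mapsto\phi+\gamma^{-1}\log a$.

\begin{thm}[{Ang--Holden--Sun \cite[Theorem 1.2]{AHS}}]\label{ahs}
Up to a constant factor, $\LF$ is obtained by applying a Haar-distributed M\"obius map to a sample of the quantum sphere measure. In particular, $\LF_1$ is obtained in this way from the unit-area sphere.
\end{thm}

We give the sphere the round metric $|dz|/(1+\kappa|z|^2)$ with $\kappa=10^{-4}$, so that $2\D$ is a small cap. Its area form $\sigma$ has mass $\pi/\kappa$.

To remove the infinite volume of the group, fix a large odd $k$. A $k$-tuple in which no point occurs more than $k/2$ times has a conformal barycenter in hyperbolic $3$-space \cite{DE}. It is smooth and equivariant, and it is the origin exactly when the Euclidean center of mass vanishes. Let $\varphi_0\ge0$ be a narrow radial bump function of the barycenter, with integral $1$ over each orbit. Then $\varphi_0$ is smooth on $(S^2)^k$ and rotation invariant. On its support the center of mass, computed on the unit sphere, has norm at most $1/4$.

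For a constant $c_1$ and $F_0\in C_c^\infty(M_{0,k})$, put
\[
\chi(\mu)=|\mu|^{-k}\int(c_1+F_0)\varphi_0\,d\mu^{\otimes k},\qquad \av X=\LF_1[\chi X].
\]
We write $\av\cdot_0$ when $c_1=1$ and $F_0=0$. Then $|\av X|\le C\av{|X|}_0$. By Theorem \ref{ahs}, for M\"obius invariant $X$,
\begin{equation}\label{gauge}
\av X=\av1_0\;\E\big[(c_1+F)X\big].
\end{equation}

For $t\ge0$, let $\mathsf B_t$ be the average of $h$ on $\{|z|=e^{-t}\}$, a standard Brownian motion. Put
\[
h^t=\big(h(e^{-t}\cdot)-\mathsf B_t\big)\big|_\D,\qquad S_t=c+\mathsf B_t-Qt,\qquad Z_t=\mu_{h^t}(\D).
\]
Then $h^t$ has the law of $h|_\D$ and is independent of $\mathsf B$. After dilation by $e^t$, the field $\phi$ becomes $S_t+h^t$ on $\D$. We call $S_t$ the \emph{level}. Let $\F_t$ be generated by the field outside $e^{-t}\D$.

To describe the view from a $\mu$-typical point, let $\LF^\bullet=e^{\gamma c}\,\LF$ and $S_t^\bullet=S_t+\gamma t$. Let $\mu^\bullet$ equal $|z|^{-\gamma^2}\mu$ on $\D$ and $\mu$ elsewhere.

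The next lemma replaces the area constraint by a smooth weight.

\begin{lem}\label{weight}
There is a bounded $C^2$ function $G(\nu)$ of a measure $\nu$ on $\D$, depending also on the field outside $\D$, such that $\av X=\LF[G(\mu)X]$ whenever $X$ depends only on $\phi|_\D$. The quantities $|G|$, $|G'|$, $|\nabla_yG'|$, $|G''|$ are bounded by a variable $\mathcal D$ for all $\nu\le\mu$, and by a variable $\mathcal D^\bullet$ for all $\nu\le\mu^\bullet$. For some $q>1$, uniformly in $j$,
\begin{equation}\label{dom}
e^{-2Qc}\|\mathcal D\|_q+e^{(\gamma-2Q)c}\|(1+Z_j)\mathcal D^\bullet\|_q\le Ce^{-\eta|c|},
\end{equation}
where the norms are taken at fixed $c$.
\end{lem}

\begin{proof}
Cover the sphere by $n_0$ caps of angular radius $1/20$. Put $\mathsf b(\mu)=\max\min(\mu(O),\mu(O'))$, the maximum being over pairs of these caps at angular distance at least $1/3$. In each pair one cap, say $O'$, is away from $2\D$.

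A tuple in the support of $\varphi_0$ has a quarter of its points outside any cap of angular radius $1/2$. So it has at least $k/4n_0$ points in each cap of some pair. Hence, for $|\mu|\in[\frac12,2]$, the function $\chi$ and the derivatives we need are $O(\mathsf b^L)$, where $L\to\infty$ as $k\to\infty$.

Let $\psi$ be smooth with values in $[0,1]$, equal to $0$ exactly on $\overline\D$, and equal to $1$ outside $2\D$. Write $h=h^\perp+\zeta\psi$, where $\zeta$ is independent of $h^\perp$ and has a Gaussian density $\mathfrak n$. The variable $\zeta$ is $\F_0$-measurable. For $a\in[\frac12,2]$, let $s$ be such that $\mu_*=e^{\gamma s\psi}\mu$ has mass $a$, and put
\[
G_a=\frac{\mathfrak n(\zeta+s)\,\chi(\mu_*)}{\gamma\,\mu_*(\psi)},
\]
with $G_a=0$ if there is no such $s$. For any test function $\mathsf g$, the average over $\zeta$ of $\chi(\mu)\mathsf g(|\mu|)$ is $\int\mathsf g(a)G_a\,da$. Since $G_a$ is continuous in $a$, we may take $G=G_1$.

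We have $\mu_*(\psi)\ge\mathsf b(\mu_*)$, and the derivative of $s$ in the mass on $\D$ is $-1/\gamma\mu_*(\psi)$. So the listed quantities are at most $C\mathsf b(\mu_*)^{L-3}e^{-\eta(\zeta+s)^2}$. Since $\mathsf b(\mu_*)\le e^{\gamma|s|}\mathsf b(\mu)$, we can take
\[
\mathcal D=C\min\big(1,e^{C|\zeta|}\mathsf b(\mu)^{L-3}\big),
\]
and define $\mathcal D^\bullet$ in the same way from $\mu^\bullet$.

For $c\ge0$, \eqref{dom} is clear. For $c<0$, take $L\ge2p+3$ and use $\mathsf b^{s_1+s_2}\le\sum\mu(O)^{s_1}\mu(O')^{s_2}$, which produces a factor $e^{\gamma(s_1+s_2)c}$. Apply the Markov property in a neighborhood of $O'$. It bounds $\mu(O')$ by a variable with all moments, times a variable which has moments of order less than $p$ and is independent of the field on $O\cup2\D$. For $\mathcal D$, choose $s_1,s_2<p$ with $s_1+s_2>p+1$. For $\mathcal D^\bullet$, choose $s_1$ small and $p-s_1<s_2<p$. H\"older's inequality gives \eqref{dom} for $q$ close to $1$.
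\end{proof}

We use \eqref{dom} together with H\"older's inequality: an error which is small in every $L^{q'}$, $q'<\infty$, stays small after integration against these weights. We abbreviate $G=G(\mu)$ and $D=G'(\mu^\bullet;0)$.

Fix $\mathsf g\in C_c^\infty(\frac12,2)$ with $\int\mathsf g(a)a^{-p-2}da=1$, and put $\Gamma(\mu)=\chi(\mu)\mathsf g(|\mu|)$. If $X$ depends only on $h|_\D$, then
\begin{equation}\label{smooth}
\LF[GX]=\LF[\Gamma X],\qquad \LF^\bullet[DX]=\LF^\bullet[\Gamma'(\mu^\bullet;0)X].
\end{equation}
Indeed, a shift of $c$ shows that the left-hand sides, with $G_a$ in place of $G$, are proportional to $a^{-p-2}$. For $X=c$, the same argument gives \eqref{smooth} up to a multiple of the value at $X=1$.

By Girsanov's formula, $\LF$ also has the rotation invariant description of \cite{DKRV}:
\begin{equation}\label{round}
\phi=\tilde h+\bar c-Q\log(1+\kappa|z|^2),\qquad \mu=C_1e^{\gamma\bar c}:\!e^{\gamma\tilde h}\!:\sigma .
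\end{equation}
Here $\tilde h$ is the free field with zero $\sigma$-mean, $\bar c$ is independent with law $C_2e^{-2Q\bar c}d\bar c$, and $C_1,C_2$ are smooth in $\gamma$. Consequently, for a rotation equivariant family $X(y)$, the integral $\LF[\int X\,d\mu]$ is $\pi/\kappa$ times the $\LF^\bullet$-integral of $X(0)$, evaluated on the field of $\mu^\bullet$. Since $\int\Gamma'd\mu=\gamma^{-1}\partial_{\bar c}\Gamma$, integration by parts in $\bar c$ gives
\begin{equation}\label{euler}
\frac\pi\kappa\,\LF^\bullet[D]=\LF\Big[\int\Gamma'd\mu\Big]=\frac{2Q}\gamma\av1 .
\end{equation}

\subsection{Loops, capacity and a partition of unity}\label{s22}

The random walk loop measure $m$ gives mass $\frac1n\prod(\deg v_i)^{-1}$ to a closed walk $(v_1,\dots,v_n)$. If $W$ is a proper set of vertices and $\Delta_W$ is the corresponding principal submatrix of the Laplacian, then \cite[Chapter 9]{LL}
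\begin{equation}\label{loops}
\log\det\Delta_W=\sum_{v\in W}\log\deg v-m(\text{loops in }W).
\end{equation}

Call a disk \emph{empty} if its interior misses $\PP$. Let $K_v$ be the union of the closed empty disks through the vertex $v$, and put $K_\omega=\bigcup_{v\in\omega}K_v$ for a loop $\omega$. We define a signed measure on continua by
\[
\M=\sum_\omega m(\omega)\,\delta_{K_\omega}+\sum_v(\mathsf a-\log\deg v)\,\delta_{K_v},
\]
with $\M=0$ if $\#\PP\le3$. The constant $\mathsf a$ is chosen in Section \ref{s23}. Formally, the total mass of $\M$ is $\mathsf a\,\#\PP-\log\tau$.

The measure $\M$ is M\"obius equivariant. Its restriction to the continua in an open disk $O$ depends only on $\PP\cap O$. Since $\det\Delta_W\ge1$, planarity and \eqref{loops} give
\begin{equation}\label{trivial}
|\M|(K\subset O)\le C\,\#(\PP\cap O).
\end{equation}

Let $P_y$ be the law of $h+y$, together with a Poisson process of intensity $\mu_{h+y}$. Let $m_B=\int d^2z\int\frac{dt}{2\pi t^2}\,\mathbb P^{\rm bridge}_{z,t}$ be the Brownian loop measure, which is conformally invariant \cite{LW}. In Section \ref{s43} we prove

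\begin{thm}\label{local}
For $\rho>0$ and $q<\infty$, under $P_y$,
\[
\big\||\M|(K\subset\tfrac14\D,\ \diam K\ge\rho)\big\|_q\le C\min(1,e^{\eta y}).
\]
As $y\to\infty$, $\M$ converges to $m_B$ in probability, vaguely on the space of non-degenerate continua in $\frac14\D$ with the Hausdorff metric.
\end{thm}

For a continuum $K\subset\C$, write the Riemann map from $\{|\xi|>1\}$ to its outer complementary component as $r(K)\xi+z(K)+O(1/\xi)$, with $r(K)>0$. The capacity $r$ and the center $z$ are continuous in $K$. Also $r\le\diam K$, and $K$ lies within $2r$ of $z$.

Fix a smooth $f_0(z,r)\ge0$, radial in $z$ and compactly supported in $\{r>0,\ |z|+2r<\frac14\}$, such that $\int f_0\,d^2z\,dr/r=1$. Put $f(K)=f_0(z(K),r(K))$, with $f(K)=0$ if $\infty\in K$, and $I_f=\int f_0\,d^2z\,dr/r^3$. With the rotations $R_u(z)=(z-u)/(1+\kappa\bar uz)$, define
\[
w(K)=\int d\sigma(u)\int_0^\infty(e^{2t}+\lambda)f(e^tR_uK)\,dt,\qquad\lambda=2\kappa/I_f .
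\]
This function is continuous and rotation invariant, and vanishes unless $K$ lies in a rotated copy of $\frac14\D$. In the Appendix we check that
\begin{equation}\label{unity}
w(K)=1+O\big((\diam K)^4\big).
\end{equation}
The next statement, proved in Section \ref{s44}, disposes of the large loops.

\begin{thm}\label{global}
Put $\mathcal E_N=\log\tau_N-\mathsf a\,\#\PP+\M(w)$. Then $\av{|\mathcal E_N|}_0$ is bounded as $N\to\infty$. If $\av1=0$, then $\av{\mathcal E_N}\to0$.
\end{thm}

\subsection{The radial process and a Poisson equation}\label{s23}

Write the harmonic extension of the boundary values of $h^t$ as $\Re\sum_{n\ge1}\alpha_n(t)z^n$. The $\alpha_n$ are independent stationary complex Ornstein--Uhlenbeck processes of rate $n$, with $\E|\alpha_n|^2=2/n$, and they are independent of $\mathsf B$; cf.\ \cite{GKRV}. Put $H=|\alpha_1|^2-2$, so that $\E H=0$ and $\E H^2=4$.

On rotation invariant functions of $\alpha$, the generator has eigenvalues $0,-2,-4,\dots$. The first two eigenspaces are spanned by $1$ and $H$. By Nelson's hypercontractivity, the corresponding decay rates hold in every $L^q$, $1<q<\infty$.

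Let $\Phi(y,h)$ be the expectation of $\M(f)$ under $P_y$, given the field. Decompose
\[
\E[\Phi(y,h)\,|\,\alpha(0)]=\Phi^0(y)+\Phi^1(y)H+\Phi^\perp(y,\alpha)
\]
orthogonally. By Theorem \ref{local}, each term is $O(\min(1,e^{\eta y}))$ in every $L^q$. As $y\to\infty$, we have $\Phi^0\to m_B(f)$, and the other two terms tend to $0$.

For every $K\subset\C$, we have $\int d^2u\int_{\mathbb R}e^{2t}f(e^t(K-u))dt=1$. Average over $|u|<\frac14$, and use \eqref{trivial} and translation invariance. This shows that the integral
\[
Y(y,\alpha)=\int_0^\infty e^{2t}\,\E\big[\Phi(y+\mathsf B_t-Qt,h^t)\,\big|\,\alpha(0)=\alpha\big]dt
\]
converges absolutely in $L^1$.

The measure $\int_0^\infty e^{2t}\,\mathbb P(\mathsf B_t-Qt\in ds)\,dt$ has density $e^{-\gamma s}/(Q-\gamma)$ for $s<0$, and $e^{-(2Q-\gamma)s}/(Q-\gamma)$ for $s>0$. So $\int e^{-\gamma y}\Phi^0(y)dy$ converges. It is an affine function of $\mathsf a$ with positive slope. \emph{We choose $\mathsf a$ so that it vanishes.} Then $Y=Y^0(y)+\beta(y)H+Y^\perp$, where, for $q\ge2$,
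\begin{equation}\label{Y}
\begin{aligned}
Y^0(y)&=\frac1{Q-\gamma}\int_0^\infty\big(e^{-(2Q-\gamma)s}-e^{-\gamma s}\big)\Phi^0(y+s)\,ds,\\
\beta(y)&=\frac1Q\int_{\mathbb R}\min(1,e^{-2Qs})\,\Phi^1(y+s)\,ds,\\
\|Y^\perp(y,\cdot)\|_q&\le C\int_0^\infty e^{-2t}\,\E\|\Phi^\perp(y+\mathsf B_t-Qt,\cdot)\|_q\,dt .
\end{aligned}
\end{equation}
Thus $Y^0$ converges and $Y^\perp\to0$ as $y\to\infty$. The function $\beta$ is different: it collects contributions from all levels, including those at which the graph is far from its scaling limit. Nevertheless, in Section \ref{s3} we prove

\begin{thm}\label{ward}
We have $m_B(f)=I_f/3\pi$, and $\beta(y)\to\beta_*:=1/(12\pi Q^2)$ as $y\to\infty$.
\end{thm}

Define the martingale increment
\[
\xi(y,h)=\int_0^1e^{2t}\Phi(y+\mathsf B_t-Qt,h^t)\,dt+e^2Y(y+\mathsf B_1-Q,\alpha(1))-Y(y,\alpha(0)).
\]
It satisfies $\E[\xi|\F_0]=0$.

\begin{prop}\label{xi}
We have $\|\xi(y,\cdot)\|_q\le C\min(1,e^{\eta y})$ for all $q<\infty$. Moreover,
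$v(y):=\E[Z\,\xi(y,h)]\to2\pi\gamma^2\beta_*$ as $y\to\infty$.
\end{prop}

\begin{proof}
The bound follows from \eqref{Y} and Theorem \ref{ward}. These also show that $\xi$ converges in every $L^q$ to $\beta_*(e^2H(1)-H(0))$ plus a constant. The constant is zero because $\E\xi=0$.

The shift $-\gamma\log|\cdot-u|$ changes $e^t\alpha_1(t)$ by a number of modulus $\gamma\min(e^{2t}|u|,|u|^{-1})$. Integrating its square over $u\in\D$ gives $\E[Ze^{2t}H(t)]=\gamma^2(\frac\pi2+2\pi t)$.
\end{proof}

\subsection{Summation over scales, a proof of Theorem \ref{main1}}\label{s24}

Put $x=\gamma^{-1}\log N$, so that $N\mu=\mu_{\phi+x}$. Write $\Phi_t=\Phi(x+S_t,h^t)$, $Y_j=Y(x+S_j,\alpha(j))$ and $\xi_j=\xi(x+S_j,h^j)$. By rotation invariance and Lemma \ref{weight},
\begin{equation}\label{start}
\frac\kappa\pi\av{\M(w)}=\LF\Big[G\int_0^\infty(e^{2t}+\lambda)\Phi_t\,dt\Big].
\end{equation}
For an integer $J\ge0$, at fixed $c$, we have in $L^1$
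\begin{equation}\label{tele}
\int_J^\infty e^{2t}\Phi_t\,dt=e^{2J}Y_J+\sum_{j\ge J}e^{2j}\xi_j .
\end{equation}

We first remove the factor $e^{2j}$. Since $\E[\xi_j|\F_j]=0$, we may subtract from $G$ its value $G(\mu1_{|z|>e^{-j}})$. The difference is the mass of $e^{-j}\D$ times an average of $G'$. Moreover,
\[
e^{2j}\mu(e^{-j}\D)=e^{\gamma c}\,e^{\gamma\mathsf B_j-\gamma^2j/2}\,Z_j .
\]
The middle factor shifts $h$ by $\gamma\min(j,\log^+\frac1{|z|})$, which leaves $h^j$ unchanged. Hence
\begin{equation}\label{tilt}
e^{2j}\LF[G\xi_j]=\LF^\bullet\big[D_j\,Z_j\,\xi(x+S_j^\bullet,h^j)\big].
\end{equation}
Here $D_j$ is an average of $G'(\nu;y)$ over $|y|\le e^{-j}$ and over measures $\nu\le\mu^\bullet$ which agree with $\mu^\bullet$ outside $e^{-j}\D$. By \eqref{dom} and Proposition \ref{xi}, the sum over $j$ and the integral over $c$ converge absolutely.

Next we decouple $D_j$ from the small scales. Let $D^{(i)}=G'(\mu^\bullet1_{|z|>e^{-i}};0)$, which is $\F_i$-measurable. For $i\le j$,
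\begin{equation}\label{approx}
|D_j-D^{(i)}|+|D-D^{(i)}|\le C\mathcal D^\bullet\min\big(1,e^{-i}+\mu^\bullet(e^{-i}\D)\big).
\end{equation}
A small moment of $\mu^\bullet(e^{-i}\D)$ decays exponentially in $i$, because $S^\bullet$ has negative drift. So the last factor is exponentially small in every $L^{q'}$.

Take $i=j/2$, and condition on $\F_i$ and on $\mathsf B$. The variable $Z\xi(y,h)$ is bounded in some $L^q$, $q>1$, uniformly in $y$. By hypercontractivity and the spectral gap, the conditional expectation of $Z_j\xi(x+S_j^\bullet,h^j)$ differs from $v(x+S_j^\bullet)$ by $O(e^{-j/2})$ in any given $L^{q'}$, for large $j$. Therefore, uniformly in $x$,
\begin{equation}\label{mix}
\begin{aligned}
e^{2j}\LF[G\xi_j]&=\LF^\bullet[D\,v(x+S_j^\bullet)]+O(e^{-\eta j}),\\
\LF[G\Phi_t]&=\LF[G\,\Phi^0(x+S_t)]+O(e^{-\eta t}).
\end{aligned}
\end{equation}
The second line is obtained in the same way, using $G(\mu1_{|z|>e^{-i}})$ in place of $D^{(i)}$.

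Finally we sum over scales. Put
\[
U^\bullet(y)=\sum_{j\ge0}\E\,v\big(y+\mathsf B_j-(Q-\gamma)j\big),\qquad U(y)=\int_0^\infty\E\,\Phi^0(y+\mathsf B_t-Qt)\,dt .
\]
For a Gaussian walk or a Brownian motion with drift $-b$, the occupation measure is $b^{-1}1_{s<0}\,ds$ plus a finite signed measure with exponential tails. So $U^\bullet$ and $U$ decay exponentially at $-\infty$, and their increments over $[y,y+s]$ are $O(1+|s|)$. As $y\to\infty$, these increments converge to $\ell^\bullet s$ and $\ell s$ respectively, where
\begin{equation}\label{slopes}
\ell^\bullet=\frac{2\pi\gamma^2\beta_*}{Q-\gamma}=\frac{\gamma^2}{6Q^2(Q-\gamma)},\qquad
\frac\pi\kappa\lambda\ell=\frac\pi\kappa\cdot\frac{\lambda I_f}{3\pi Q}=\frac2{3Q}.
\end{equation}

The variables $v(x+S_j^\bullet)+U^\bullet(x+S_{j+1}^\bullet)-U^\bullet(x+S_j^\bullet)$ are centered given $\F_j$ and bounded in every $L^{q'}$. By \eqref{approx}, their $\LF^\bullet$-integrals against $D$ are $O(e^{-\eta j})$. The analogous statement holds for $U$ and $G$. Combining this with \eqref{start}, \eqref{tele} and \eqref{mix}, we obtain, uniformly in $x$,
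\begin{multline}\label{key}
\frac\kappa\pi\av{\M(w)}=\LF\Big[G\Big(\int_0^J(e^{2t}+\lambda)\Phi_t\,dt+e^{2J}Y_J\Big)\Big]\\
+\LF^\bullet\big[D\,U^\bullet(x+S_J^\bullet)\big]+\lambda\,\LF\big[G\,U(x+S_J)\big]+O(e^{-\eta J}).
\end{multline}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $J=0$ in \eqref{key}. The first term is bounded. By \eqref{euler} and \eqref{slopes},
\[
\frac{\av{\M(w)}_0}{\av1_0}=\Big(\frac{\gamma}{3Q(Q-\gamma)}+\frac2{3Q}+o(1)\Big)x=\Big(\frac1{3(1-\gamma^4/16)}+o(1)\Big)\log N .
\]
Since $\E\,\#\PP=N$, Theorem \ref{global} and \eqref{gauge} give \eqref{kpz}.
\end{proof}

\subsection{Variation of the central charge, a proof of Theorem \ref{main2}}\label{s25}

Take $c_1=-\E F$, and keep this constant fixed when $\gamma$ varies. Then $\av1=0$, and $\LF^\bullet[D]=0$ by \eqref{euler}. So constants drop out of \eqref{key}. Letting $x\to\infty$ and then $J\to\infty$, we get
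\begin{equation}\label{lim}
\lim_{N\to\infty}\av{\M(w)}=\lim_{J\to\infty}\Big(\frac\pi\kappa\beta_*\LF\big[Ge^{2J}H(J)\big]+\frac\pi\kappa\ell^\bullet\,\LF^\bullet[DS_J^\bullet]+\frac2{3Q}\LF[GS_J]\Big).
\end{equation}
By \eqref{smooth}, we may replace $G$ and $D$ by $\Gamma$ and $\Gamma'$.

We compute in the description \eqref{round}. Let $\mathsf C$ be the covariance of $\tilde h$, and put
\[
\mathsf I=\LF[\bar c\,\Gamma],\qquad\mathsf J=\LF\Big[\iint\mathsf C(y,y')\,\Gamma''(\mu;y,y')\,d\mu\,d\mu\Big].
\]
These integrals converge locally uniformly in $\gamma$. Indeed, $\Gamma$ and its derivatives are $O(\mathsf b^L)$ and vanish unless $|\mu|\in[\frac12,2]$, so the proof of \eqref{dom} applies. On this event, Jensen's inequality gives
\[
\iint|\mathsf C|\,d\mu\,d\mu\le C+C\log^+\iint\operatorname{dist}^{-\eta}d\mu\,d\mu .
\]
For small $\eta$ and $\bar c=0$, the last energy has a finite positive moment, by a dyadic decomposition. So its logarithm has all moments. This also holds uniformly for mollifications of $\tilde h$, which justifies the Gaussian calculus below.

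By rotation invariance and \eqref{euler}, $\LF[\int\Gamma'\,\mathsf k\,d\mu]=0$ for every bounded deterministic function $\mathsf k$. Thus only second derivatives of $\Gamma$ survive Gaussian integration by parts in $\tilde h$.

Up to a constant, $S_J$ is $\bar c$ plus a circle average of $\tilde h$. The variable $e^J\alpha_1(J)$ represents the average of $\nabla\tilde h$ over $e^{-J}\D$. Disk averages of $\nabla\mathsf C(\cdot,y)$ are $O(1/\operatorname{dist}(\cdot,y))$, and $\int\nabla\mathsf C(\cdot,y)\cdot\nabla\mathsf C(\cdot,y')\,d\sigma=2\pi\mathsf C(y,y')$. Averaging over rotations and using dominated convergence, we find
\[
\frac\pi\kappa\LF\big[\Gamma e^{2J}H(J)\big]\to2\pi\gamma^2\mathsf J,\qquad
\frac\pi\kappa\LF^\bullet[\Gamma'S_J^\bullet]\to\frac{2Q}\gamma\mathsf I+\gamma\mathsf J,\qquad
\LF[\Gamma S_J]=\mathsf I .
\]
Substitution in \eqref{lim} gives
\begin{equation}\label{lim2}
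\lim_{N\to\infty}\av{\M(w)}=\frac\gamma{6Q(Q-\gamma)}\Big(\gamma\mathsf J+\frac{4Q-2\gamma}\gamma\,\mathsf I\Big).
\end{equation}

Now differentiate $\LF[\Gamma]$ in $\gamma$. By Kahane's interpolation formula \cite{BP}, the chaos $:\!e^{\gamma\tilde h}\!:$ contributes $\gamma\mathsf J$. The factor $e^{\gamma\bar c}$ contributes $\frac{2Q}\gamma\mathsf I$. The density $e^{-2Q\bar c}$ contributes $\frac{2(Q-\gamma)}\gamma\mathsf I$. Normalizing constants contribute multiples of $\av1=0$.

So the bracket in \eqref{lim2} is $\partial_\gamma\av1$, which equals $\av1_0\,\partial_\gamma\E F$ by \eqref{gauge}. Since $d\cc/d\gamma=12Q(Q-\gamma)/\gamma$,
\[
\lim_{N\to\infty}\av{\M(w)}=2\av1_0\,\frac d{d\cc}\E F .
\]
Finally, $\av{\#\PP}=N\av1=0$ and $\av{\log\tau_N}=\av1_0\operatorname{Cov}(\log\tau_N,F)$. Theorem \ref{main2} now follows from Theorem \ref{global}.\qed

\section{M\"obius symmetry, a proof of Theorem \ref{ward}}\label{s3}

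Both assertions of Theorem \ref{ward} come from one identity on the M\"obius group. Put $T_\eps(z)=z/(1+\eps z)$ and $\Box=\partial_\eps\partial_{\bar\eps}|_{\eps=0}$.

On the group of affine maps $b(z)=u+sz$, let $d_Lb=d^2u\,d^2s/2\pi|s|^4$ be the left Haar measure, and let $d_Rb$ be its image under inversion. The normalization of $f$ says that
\[
\int f(b^{-1}K)\,d_Lb=\int f(bK)\,d_Rb=1 .
\]

\begin{lem}\label{W}
Let the M\"obius group act on objects $\varpi$, each carrying a continuum $K$. Let $\mathbb N$ be an affine invariant signed measure on those with $K\subset\C$. Let $X(\varpi)$ be $C^2$ along orbits, with its $C^2$ norms over the relevant compact sets integrable for $f|\mathbb N|$. Put $\overline X(\varpi)=\int(fX)(b\varpi)\,d_Rb$. Then
\[
\Box\,\mathbb N\big[(fX)(T_\eps\varpi)\big]=\mathbb N\big[f(\varpi)\,\Box\overline X(T_\eps\varpi)\big].
\]
\end{lem}

\begin{proof}
Insert $1=\int f(b^{-1}\varpi)d_Lb$ and use invariance. The left-hand side becomes $\mathbb N[f\,\Box\int\Psi(T_\eps b)d_Lb]$, where $\Psi(g)=(fX)(g\varpi)$. For small $\eps$, only a compact set of $b$ contributes.

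Use the first three entries $(m_1,m_2,m_3)$ of a matrix in ${\rm SL}_2(\C)$ as coordinates. For $b=(m_1,m_2,0)$, we have $d_Rb=C\,d^2m_1d^2m_2$ and $d_Lb=|m_1|^{-4}d_Rb$. Also
\[
T_\eps b=(m_1,m_2,\eps m_1),\qquad bT_\eps=(m_1+\eps m_2,m_2,\eps/m_1).
\]
Hence $\Box\int\Psi(T_\eps b)d_Lb$ and $\Box\int\Psi(bT_\eps)d_Rb$ both equal $\int|m_1|^{-2}\partial_3\bar\partial_3\Psi\,d_Rb$. In the second case, the terms containing $\partial_1$ or $\bar\partial_1$ are total derivatives.
\end{proof}

By \eqref{capexp} in the Appendix,
\begin{equation}\label{box}
\Box\log r(T_\eps K)=r(K)^2,\qquad\Box\log|1-\eps\,z(T_\eps K)|=r(K)^2 .
\end{equation}

\begin{proof}[Proof of the first assertion of Theorem \ref{ward}]
By affine invariance, $(z,r)$ has law $\mathsf k\,d^2z\,dr/r^3$ under $m_B$, where $\mathsf k=m_B(fr^2)$.

Apply Lemma \ref{W} to $\mathbb N=m_B$ and $X=\log r-\frac12\log\mathsf t$, where $\mathsf t$ is the duration of the loop. The left-hand side vanishes by conformal invariance. We have $\overline X=X$, because $X$ is affine invariant.

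The duration of $T_\eps\omega$ is $\int|1+\eps\omega_s|^{-4}ds$. So $\Box\frac12\log\mathsf t=2\,{\rm Var}$, where ${\rm Var}$ is the variance of the position of $\omega$ at a uniform time. For the planar bridge of unit duration, $\E\,{\rm Var}=1/6$. Thus
\[
\mathsf k=2m_B(f\,{\rm Var})=\frac2\pi\cdot\frac16=\frac1{3\pi}.\qedhere
\]
\end{proof}

Let $\mathbb M=\int P_y\,dy$. The free field modulo constants is conformally invariant, so $\mathbb M$ is invariant under $\phi\mapsto\phi\circ g$ for M\"obius $g$. It is also invariant under adding constants, and hence under the action $g\cdot\phi$ of affine maps.

\begin{proof}[Proof of the second assertion of Theorem \ref{ward}]
Let $\vartheta$ be a smooth radial probability density supported in $\{1<|z|<2\}$. Let $\Theta$ be smooth, equal to $1$ near $-\infty$ and to $0$ near $+\infty$. Apply Lemma \ref{W} to
\[
\mathbb N=\mathbb M(d\phi)\,\E[\M(dK)\,|\,\phi],\qquad X=\Theta(\phi(\vartheta)-y).
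\]
The integrability follows from Theorem \ref{local}.

By equivariance of $\M$ and invariance of $\mathbb M$, the left-hand side is
\[
\Box\,\mathbb M\big[(\Phi X)(\phi-2Q\log|1-\eps z|)\big].
\]
This shift does not change $\phi(\vartheta)$, and it adds $2Q\eps^n/n$ to $\alpha_n$. Applied to the resulting Gaussian density, $\Box$ gives $Q^2H$. Moreover, $h(\vartheta)$ is independent of $h|_\D$. So the left-hand side equals
\[
4Q^2\int\E\,\Theta(s+h(\vartheta))\;\Phi^1(y+s)\,ds=4Q^3\beta(y)+o(1).
\]
For the last step, note that $\E\,\Theta(s+h(\vartheta))-\min(1,e^{-2Qs})$ is integrable, and that $\Phi^1$ is bounded and tends to $0$.

On the right-hand side, write $\phi=h+y+s$. Then $\Box\overline X$ does not depend on $y$ and is continuous in $K$. It is bounded by a variable with all moments. It vanishes when $|s|$ exceeds a variable with Gaussian tails, since $\overline X$ is then identically $0$ or $1$. By Theorem \ref{local}, we may therefore replace $\M$ by $m_B$ as $y\to\infty$.

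Now $\int(\Theta(s+s')-\Theta(s))ds=-s'$, and $\E[(g\cdot h)(\vartheta)]=Q\log|(g^{-1})'(0)|$. For $g=bT_\eps$ with $b^{-1}(z)=u+s_1z$, this logarithm is $\log|s_1|-2\log|1-\eps u|$. Under the probability measure $f(bT_\eps K)d_Rb$, the ratio $|s_1|/r(T_\eps K)$ has a fixed law, and $u$ is radially distributed around $z(T_\eps K)$. By the mean value property and \eqref{box}, the right-hand side converges to
\[
-Q\,m_B\Big[f\;\Box\big(\log r(T_\eps K)-2\log|1-\eps z(T_\eps K)|\big)\Big]=Q\,m_B(fr^2)=\frac Q{3\pi}.
\]
Hence $\beta(y)\to1/(12\pi Q^2)$.
\end{proof}

\section{Loop measures: discrete and continuous}\label{s4}

It remains to prove Theorems \ref{local} and \ref{global}. Section \ref{s41} bounds the number of large empty disks, and Section \ref{s42} bounds masses of loops in terms of it. Section \ref{s43} proves convergence to Brownian loops, and Section \ref{s44} treats the whole sphere.

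Let $\rho_v$ be the largest radius of an empty disk through $v$. The Voronoi cell of $v$ has diameter between $\rho_v$ and $2\rho_v$, and $K_v$ lies within $2\rho_v$ of $v$. Euclidean and spherical radii are comparable in $\D$. For $\delta\le1/20$, put
\[
V_\delta=\{v:\rho_v\ge\delta\},\qquad n_\delta=\#(V_\delta\cap\tfrac12\D),\qquad\K(O)=\sum_{v\in\PP\cap O}\min(\rho_v,\delta)^2 .
\]

\subsection{Large empty disks}\label{s41}

The number of points in $\D$ has only moments of order less than $p$. The quantities above behave much better, and this is what allows us to treat all $\gamma<2$.

\begin{lem}\label{moments}
Under $P_y$, for all $q<\infty$, we have $\E n_\delta^q\le Ce^{-\gamma|y|}$ and $\|\K(\frac13\D)\|_q\le C\min(1,e^{\eta y})$.
\end{lem}

\begin{proof}
Each $v\in V_\delta$ is the apex of an empty sector of radius $\delta$ and angle $\pi/4$, in one of eight fixed positions. Put $M=e^{\gamma y}$. By the Mecke and Girsanov formulas, the $n$-th factorial moment of $n_\delta$ is bounded by a sum of $8^n$ integrals
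\[
M^n\int_{(\frac12\D)^n}\prod_{i<j}d_{ij}^{-\gamma^2}\;\E\exp\Big(-\frac Mn\sum_i\nu(O_i)\Big)\,dz .
\]
Here $d_{ij}=|z_i-z_j|$, $\nu=\prod_j|\cdot-z_j|^{-\gamma^2}\mu_h$, and $O_i$ is any disk in the sector at $z_i$.

Let $\eps_1=1$, $\eps_i=\min_{j<i}d_{ij}$ and $D_{ij}=\max(\eps_i,d_{ij})$. Choose $O_i$ of radius comparable to $\eps_i$, within distance $\eps_i$ of $z_i$. Then
\[
\nu(O_i)\ge C^{-1}\eps_i^{\gamma Q}\,e^{\gamma h_i}\,Z^{(i)}\prod_{j=1}^nD_{ij}^{-\gamma^2},
\]
where $h_i$ is the average of $h$ on $\partial O_i$, and $Z^{(i)}$ has the law of $Z$. For $i\le j$, we have $\operatorname{Cov}(h_i,h_j)\le C-\log D_{ij}$.

Use $e^{-t}\le Ct^{-\theta}$, with $\theta=1-\eta$ for $i\ge2$ and with an arbitrary $\theta_1\ge0$ for $i=1$. Apply H\"older's inequality, with exponent $1+\eta^2$ on $\prod_{i\ge2}e^{-\gamma\theta h_i}$. The other random factors have all moments. Collecting powers, the integrand, including $M^n$, is at most
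\[
CM^{1+(n-1)\eta-\theta_1}\prod_{j\ge2}\Big(\eps_j^{-2+\gamma Q\eta-C_n\eta^2}\prod_{i<j}(D_{ij}/d_{ij})^{\gamma^2\eta}\Big).
\]

Fix $j$, and put $s_0=1$ and $s_i=\min_{l\le i}d_{lj}$. Since $\eps_i\le d_{ij}+s_{i-1}$, we have $D_{ij}/d_{ij}\le2s_{i-1}/s_i$. So $\prod_{i<j}D_{ij}/d_{ij}\le2^n/\eps_j$. As $Q>\gamma$, the total exponent of $\eps_j$ exceeds $-2$ for small $\eta$. We can then integrate over $z_n,\dots,z_1$ in turn. The choices $\theta_1=0$ and $\theta_1=n+1$ give the first bound.

For the second, note that
\[
\K(\tfrac13\D)\le C\int_{|u|<3/5}\ \sum_{j\ge1}n_\delta\big(e^j(\PP-u)\big)\,d^2u .
\]
By translation invariance, it suffices to bound the sum at $u=0$. Given $\mathsf B$, its $j$-th term has $L^q$ norm at most $Ce^{-\eta|y+\mathsf B_j-Qj|}$. The sum of these norms has $L^q$ norm at most $C\min(1,e^{\eta y})$, after decreasing $\eta$. For $y<0$ this is a Gaussian computation. In general, the number of visits of the walk to any unit interval has a uniform geometric tail.
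\end{proof}

\subsection{Deterministic bounds on masses of loops}\label{s42}

Let $\PP$ be a finite subset of the sphere. Let $W\subset\PP\setminus V_\delta$, and put $\K=\K(O)$, where $O$ contains $W$ and its neighbors. Let $A$ be the set of vertices in a cap, and let $B$ be a set of vertices at distance at least $20\delta$ from that cap. Constants may depend on $\delta$.

\begin{lem}\label{det}
a) Suppose that the Voronoi cells of $\PP\setminus W$ cover a continuum of diameter $\delta$. Then the loops in $W$ meeting both $A$ and $B$ have mass at most $C\K^2$. The same bound holds for the loops in $W$ with $\diam K_\omega\ge50\delta$.

b) Suppose that $W=\PP$, and that $A$ and $B$ are the vertex sets of caps of radius at least $10\delta$. Let $\mathcal C$ be the effective conductance between them. Let $\mathsf T$ be the transition matrix on $A$ of the walk run until it hits $B$ and then $A$. Then
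\begin{equation}\label{split}
\log\tau=\sum_v\log\deg v-m(\text{loops missing $A$ or $B$})-\log\mathcal C-\mathcal I,
\end{equation}
where $\mathcal I=\sum_{n\ge1}(\Tr\mathsf T^n-1)/n$. Moreover, $0\le\mathcal I\le C\K^2$ and $(C\K)^{-1}\le\mathcal C\le C\K$.
\end{lem}

\begin{proof}
\emph{Energy bounds.} An edge $e=vv'$ and its dual Voronoi edge both have diameter at most $2\rho_e$, where $\rho_e=\min(\rho_v,\rho_{v'})$. A planar graph can be oriented with out-degrees at most $3$. So $\sum\rho_e^2\le3\K$, the sum being over edges meeting $W$. Thus Lipschitz functions have Dirichlet energy $O(\K)$ on these edges.

Conversely, let $u$ be constant outside $W$. Suppose that $u\ge1$ on one connected union of cells of diameter at least $\delta$, and $u\le0$ on another. A circle with uniform center and radius meets both with probability at least $C^{-1}$. It meets the dual of $e$ with probability $O(\rho_e)$. Hence $C^{-1}\le\sum|du(e)|\rho_e$, and the energy of $u$ is at least $(C\K)^{-1}$. These two facts give the bounds on $\mathcal C$.

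\emph{Green functions.} Enumerate $A\cap W$ as $v_1,v_2,\dots$, and put $W_i=W\setminus\{v_1,\dots,v_{i-1}\}$ and $\G_i=\Delta_{W_i}^{-1}$. In case b) we take $i\ge2$. Let $\Sigma$ be the set of vertices at distance at least $10\delta$ from the cap of $A$. Let $s$ be a vertex at which a walk from $A$ can enter $\Sigma$.

Truncating $\G_i(s,\cdot)$ to an interval $[g',g'']$ gives a function of energy at most $g''-g'$. By the maximum principle, each $z\in B$ with $\G_i(s,z)>0$ is joined to $s$ by a path on which $\G_i(s,\cdot)\ge\G_i(s,z)$. In case a), the function vanishes outside $W$. In case b), each $z'\in B$ is joined to $A$ by a path on which it is at most $\G_i(s,z')$. The lower bound on energy now gives
\begin{equation}\label{green}
\max_B\G_i(s,\cdot)\le C\K\ \text{ in case a)},\qquad\operatorname{osc}_B\G_i(s,\cdot)\le C\K\ \text{ in case b)}.
\end{equation}

\emph{A telescoping sum.} Let $u_i$ be the probability that the walk from $v_i$ reaches $\Sigma$ before leaving $W_i$. Let $\G_i^\Sigma$ and $\G_i^B$ be the Green functions with additional killing on $\Sigma$ and on $B$.

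Consider the least energy of a function equal to $1$ on $\Sigma\cap W$ and to $0$ outside $W_i$. Removing $v_i$ increases it by $u_i^2/\G_i^\Sigma(v_i,v_i)$. Let $u\in[0,1]$ be the minimizer for $i=1$, and let $\phi$ be a Lipschitz function equal to $0$ on $A$ and to $1$ on $\Sigma$. By harmonicity, the energy of $u\phi$ exceeds that of $u$ by $\sum_{vv'}u(v)u(v')(d\phi)^2$. Therefore
\begin{equation}\label{cap}
\sum_i\frac{u_i^2}{\G_i^\Sigma(v_i,v_i)}\le C\K .
\end{equation}

\emph{Proof of a).} By \eqref{loops}, the mass in question is $\sum_i\log\big(\G_i(v_i,v_i)/\G_i^B(v_i,v_i)\big)$. Let $\pi_i$ be the hitting distribution of $B$ from $v_i$ in $W_i$. Its mass is at most $u_i$. Decomposing at the entrance to $\Sigma$ and using \eqref{green}, we get
\[
(\G_i-\G_i^B)(v_i,v_i)=\sum_{z\in B}\pi_i(z)\,\G_i(v_i,z)\le C\K u_i^2 .
\]
Since $\G_i^B\ge\G_i^\Sigma$, \eqref{cap} proves the first claim. The second follows by covering the sphere with caps of radius $\delta$.

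\emph{Proof of b).} Define $\mathcal I$ by \eqref{split}. By \eqref{loops},
\[
e^{\mathcal I}=\frac{\det\Delta_{\PP\setminus A}\,\det\Delta_{\PP\setminus B}}{\tau\;\mathcal C\,\det\Delta_{\PP\setminus(A\cup B)}} .
\]
The Schur complement of the Laplacian on $A$ is $P(1-\mathsf T)$, where $P$ is the Schur complement of $\Delta_{\PP\setminus B}$. The entries of $P$ sum to $\mathcal C$, so the cofactors of $P(1-\mathsf T)$ equal $\det P\cdot\det'(1-\mathsf T)/\mathcal C$. This gives $e^{-\mathcal I}=\det'(1-\mathsf T)$, and hence the series. The eigenvalues of $\mathsf T$ lie in $[0,1]$, so $\mathcal I\ge0$.

By Kirchhoff's theorem, we also have $\mathcal I=\sum_{i\ge2}\log\big(\G_i(v_i,v_i)/\tilde\G_i(v_i,v_i)\big)$, where $\tilde\G_i\ge\G_i^\Sigma$ refers to the graph with $B$ contracted to a point. If $\nu_i$ is the equilibrium probability measure of $B$ in $W_i$, then
\[
(\G_i-\tilde\G_i)(v_i,v_i)=\sum_{z\in B}\big(\pi_i(z)-|\pi_i|\nu_i(z)\big)\G_i(v_i,z)\le C\K u_i^2
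\]
by \eqref{green}. We conclude by \eqref{cap}.
\end{proof}

\subsection{Convergence of loop measures, a proof of Theorem \ref{local}}\label{s43}

We use the following invariance principle.

\begin{thm}[{Gwynne--Miller--Sheffield \cite[Theorems 1.16 and 3.10]{GMS}}]\label{gms}
Let $\mathcal H$ be a random locally finite tiling of $\C$ by compact polygons, and let $H_0$ be the cell of the origin. Assume the following.
\begin{enumerate}
\item $\E\int X(\mathcal H,0,z)d^2z=\E\int X(\mathcal H,z,0)d^2z$ for every $X\ge0$ which is translation invariant and homogeneous of degree $-2$ under dilations.
\item Events invariant under translations and dilations have probability $0$ or $1$.
\item $\E[\diam(H_0)^2\deg(H_0)/{\rm Area}(H_0)]<\infty$.
\end{enumerate}
Then almost surely, as $\eps\to0$, simple random walk on the cells of $\eps\mathcal H$ converges, modulo time parametrization, to a Brownian motion with deterministic non-degenerate covariance. The convergence is locally uniform in the starting point.
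\end{thm}

It was applied to intrinsic Voronoi cells of the Brownian plane in \cite{GMS2}, and our verification follows the same plan. For Delaunay triangulations with geometric conductances, see \cite{BG}.

\begin{prop}\label{ip}
Under $P_y$, as $y\to\infty$, simple random walk stopped on leaving $\frac13\D$ converges to Brownian motion modulo time parametrization. The convergence holds in probability, uniformly in the starting point.
\end{prop}

\begin{proof}
Under $\mathbb M$, the level $(S_t)_{t\in\mathbb R}$ is a stationary Brownian motion with drift $-Q$. Dilate the field so that the level first hits $0$ at time $0$. This gives a probability measure $P^\infty$, the $0$-quantum cone of \cite{DMS}, and
\begin{equation}\label{unfold}
\E^\infty\int_{\mathbb R}X(e^t\PP)\,dt=C_0\,\mathbb M[X(\PP)]\qquad\text{for }X\ge0 .
\end{equation}
If we dilate the cone to the first hitting time of the level $y$, its restriction to $\D$ has the law given by $P_y$. The dilation factor tends to $0$ as $y\to\infty$. So it suffices to apply Theorem \ref{gms} to the Voronoi tiling under $P^\infty$. The covariance is then scalar by rotation invariance. Every sector has infinite mass, so the cells are compact.

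Hypothesis 1 follows from \eqref{unfold} in polar coordinates and the translation invariance of $\mathbb M$.

By hypothesis 1, the expectation in hypothesis 3 is at most $C\,\E^\infty\sum_{|v|\le\rho_v}\deg v$. Use \eqref{unfold} to rescale $\rho_v$ into $[\frac1{20},\frac1{10}]$. This gives the bound $C\int\E_y[n_{1/20}\,\#(\PP\cap\D)]dy$. It is finite by the estimates in the proof of Lemma \ref{moments} and H\"older's inequality. Indeed, $\theta_1$ there is arbitrary, so all moments of $n_{1/20}$ decay faster than any exponential as $y\to+\infty$.

For hypothesis 2, let $E$ be an invariant event. Approximate $1_E$ in $L^1(P^\infty)$ by a dilation invariant function $X\in[0,1]$ of finitely many points nearest to the origin. Put $\bar P_y=\int_y^{y+1}P_s\,ds$. Modulo dilations, its density with respect to $P^\infty$ is proportional to the time spent by the level in $[y,y+1]$. The law of this time does not depend on $y$. So $X(\PP)$ is close to $1_E$ in $L^1(\bar P_y)$, uniformly in $y$.

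The same holds for $X(\PP-\frac12)$, because translation preserves $\mathbb M$ and changes the level by a fixed Gaussian variable. Now condition on the field outside small disks around $0$ and $\frac12$. By the Markov property and the mixing of $\alpha$, the two variables become independent as $y\to\infty$, each with its law under $P^\infty$. Hence $P^\infty(E)=P^\infty(E)^2$.
\end{proof}

Arguments of the following kind appear in \cite{DG,Pang}. We include one which needs no bound on the density of vertices.

\begin{lem}\label{conv}
Consider planar graphs whose mesh tends to $0$ in a domain $\Omega$, and whose walks converge there to Brownian motion as in Proposition \ref{ip}. If $\Omega$ is a bounded planar domain, then $m\to m_B$ vaguely on non-degenerate continua in $\Omega$. If $\Omega$ is the sphere, then, for fixed caps $A$ and $B$, the quantity $\mathcal I$ converges to a limit independent of the graphs.
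\end{lem}

\begin{proof}
Let $u\ge0$ be harmonic in a disk around $v$, and let $v'$ be very close to $v$. By the maximum principle, $u\ge u(v')$ along a path from $v'$ to the boundary. With probability close to $1$, the walk from $v$ surrounds $v'$ before leaving the disk, and so hits this path. Thus $u(v)\ge(1-\eps)u(v')$, where $\eps$ is small when the mesh and $|v-v'|$ are.

By a partition of unity, it suffices to consider a test function $X\ge0$ supported on continua meeting a disk $A$ and the complement $B$ of a larger disk. Rooting a loop at its entrances to $A$, we get
\[
m(X)=\sum_{n\ge1}\frac1n\sum_{a,b}\E_a\otimes\E_b\big[X(\omega_1\cup\omega_2);\ \omega_1\text{ ends at }b,\ \omega_2\text{ ends at }a\big].
\]
Here $\omega_1$ is stopped on entering $B$, and $\omega_2$ on completing its $n$-th passage from $B$ to $A$.

Cut the two circles into short arcs. Up to a small error, we may make $X$ ignore the part of each path before it leaves a small fixed disk around its initial arc. With the endpoints held fixed, the summand is then harmonic in each starting point. By the first paragraph, the starting points can be replaced by representatives of their arcs, with a small relative error.

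Summing over the endpoints leaves finitely many expectations for each $n$, and these converge. They decay geometrically in $n$, because the paths must stay in a compact subset of $\Omega$. So $m(X)$ has a limit independent of the graphs. For the square lattice, the limit is $m_B(X)$ by \cite{LT}.

On the sphere, the same argument with $X=1$ shows that $\Tr\mathsf T^n$ converges to the trace of the $n$-th power of the Brownian kernel. That trace tends to $1$ as $n\to\infty$. Hence the second eigenvalue of $\mathsf T$ stays away from $1$, and the series for $\mathcal I$ converges uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Choose $\delta$ much smaller than $\rho$. Let $W$ be the set of vertices $v\notin V_\delta$ with $K_v\subset\frac14\D$. By Lemma \ref{det}a), the loops in $W$ contribute at most $C\K(\frac13\D)^2$.

Put $n=2+\#(\PP\cap\D)$. The relevant loops through a given vertex $v$ have mass at most $\log(\deg v\cdot\G(v,v))\le2\log n$, where $\G$ is the Green function of the set $\{v:K_v\subset\frac14\D\}$. So the remaining loops and the vertex terms contribute at most $Cn_\delta\log n$. Since $\|\log n\|_q\le C(1+|y|)$, Lemma \ref{moments} gives the moment bound.

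The mesh tends to $0$ by Lemma \ref{moments}. So the convergence follows from Proposition \ref{ip} and Lemma \ref{conv}.
\end{proof}

\subsection{Macroscopic loops, a proof of Theorem \ref{global}}\label{s44}

Let $A$ be the cap $\D$ and $B$ the antipodal cap, and fix a small $\delta$. By Lemma \ref{weight} and rotation invariance, the estimates proved under $P_y$ transfer to $\av\cdot_0$ on the whole sphere. Thus $\K=\K(S^2)$ has bounded moments, the moments of $\#V_\delta$ are $O(N^{-\eta})$, and the walk converges to Brownian motion in probability. By \eqref{unity} and Theorem \ref{local}, for small $\rho$,
\begin{equation}\label{small}
\big\langle|\M|\big(|w-1|\,1_{\diam K\le\rho}\big)\big\rangle_0\le C\int_{-\log\rho-C}^\infty e^{-2t}dt\le C\rho^2 .
\end{equation}

Apart from the term in \eqref{small} with $\rho=50\delta$, we claim that
\[
|\mathcal E_N|\le C+C\K^2+C\,\#V_\delta\,\log(2+\#\PP).
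\]
If $V_\delta=\emptyset$, this follows from Lemma \ref{det}b), and from Lemma \ref{det}a) for $\PP\setminus A$ and $\PP\setminus B$.

Otherwise take $W=\PP\setminus V_\delta$. Effective resistances lie in $[1/\#\PP,\#\PP]$, so $|\log\tau-\log\det\Delta_W|\le\#V_\delta\log\#\PP$. The cell of any vertex in $V_\delta$ has diameter at least $\delta$, so Lemma \ref{det}a) applies to the large loops in \eqref{loops}. The terms of $\M(w)$ involving $V_\delta$ are bounded as in the proof of Theorem \ref{local}. This proves the claim. Together with \eqref{small}, it shows that $\mathcal E_N$ is uniformly integrable.

By \eqref{split}, \eqref{small} and Lemma \ref{conv}, the variable $\mathcal E_N+\log\mathcal C(A,B)$ converges in probability to a constant. Here we use that Brownian loops which touch a given circle without crossing it have zero measure.

For a smaller concentric cap $A'\subset A$, the ratio $\mathcal C(A',B)/\mathcal C(A,B)$ is the probability of hitting $A'$ before $B$, starting from the equilibrium measure of $A$. It converges to a positive constant. We can change $B$ in the same way. So, for each fixed $j$, we may replace $\mathcal C(A,B)$ by the conductance of an annulus inside $\frac14e^{-j}\D$. Therefore, for bounded Lipschitz $\Theta$,
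\[
\av{\Theta(\mathcal E_N)}=\LF\big[G\,\Theta_{j,N}(S_j,h^j)\big]+o(1),\qquad|\Theta_{j,N}|\le\|\Theta\|_\infty .
\]

Fix $i$ and let $j\to\infty$. The variance of $S_j-S_i$ tends to infinity, and $\alpha$ has a spectral gap. So the conditional expectation of $\Theta_{j,N}$ given $\F_i$ differs from a deterministic number by a quantity tending to $0$ in probability, uniformly in $N$.

The weight $G$ is approximated in $L^1(\LF)$ by $\F_i$-measurable functions. If $\LF[G]=\av1=0$, it follows that $\av{\Theta(\mathcal E_N)}\to0$. Uniform integrability gives $\av{\mathcal E_N}\to0$.\qed

\appendix
\section{Appendix: capacity under M\"obius maps}

Here we prove \eqref{box} and \eqref{unity}. Let $\Xi(\xi)=r\xi+z+q_1/\xi+\cdots$ be the exterior Riemann map of $K$, and put $q=3rq_1$. By the area theorem, $|q|\le3r^2$.

The number $s=1/\Xi^{-1}(-1/\eps)=-r\eps+O(\eps^2)$ is holomorphic in $\eps$. The map $T_\eps\circ\Xi\circ T_s$ fixes $\infty$. It has the form $\mathsf r\,\xi+\mathsf z+O(1/\xi)$, with holomorphic coefficients
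\[
\mathsf r=r(1-2z\eps)+O(\eps^2),\qquad\mathsf z=z-(z^2+q)\eps+O(\eps^2).
\]
Precomposing with $\xi\mapsto(\xi+\bar s)/(1-|s|^2)$ gives a Riemann map of $T_\eps K$. Hence
\begin{equation}\label{capexp}
r(T_\eps K)=\frac{|\mathsf r|}{1-|s|^2},\qquad z(T_\eps K)=z-(z^2+q)\eps-r^2\bar\eps+O(|\eps|^2).
\end{equation}
These functions are real analytic in $\eps$, and their derivatives are continuous in $K$. This gives \eqref{box}.

To prove \eqref{unity}, rotate so that $0\in K$, and suppose that $r=r(K)$ is small. Only $u=O(r)$ contribute to $w(K)$, and the restriction $t\ge0$ is void. We have
\[
R_u(\cdot)=(1+\kappa|u|^2)^{-1}\,T_\eps(\cdot-u),\qquad\eps=\frac{\kappa\bar u}{1+\kappa|u|^2}.
\]
Put $z_0=z-u$, $r_u=r(R_uK)$ and $v=z(R_uK)/r_u$. By \eqref{capexp}, up to errors $O(r^4)$ after rescaling $K$ to unit size,
\[
rv=z_0+\kappa u(|z_0|^2-r^2)-\kappa\bar uq,\qquad\frac{d\sigma(u)}{r_u^2}=\big(1+4\kappa\Re(u\bar z_0)\big)\frac{d^2u}{r^2}.
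\]
The Jacobian of $u\mapsto rv$ is $1-2\kappa(|z_0|^2-r^2-\Re(u\bar z_0))+O(r^4)$. Therefore
\[
\frac{d\sigma(u)}{r_u^2}=\big(1-2\kappa r^2+2\kappa r\Re(z\bar v)+O(r^4)\big)\,d^2v .
\]

Substitute $\varrho=e^tr_u$. The part of $w(K)$ containing $e^{2t}$ is the integral of the last expression against the radial probability density $\int f_0(\varrho v,\varrho)\varrho\,d\varrho$. It equals $1-2\kappa r^2+O(r^4)$. The other part equals $\lambda I_fr^2+O(r^4)=2\kappa r^2+O(r^4)$. This proves \eqref{unity}.

\end{document}
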